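\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\providecommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\title[Sharp conditions for $C^{2,\alpha}$-regularity]{Sharp Conditions for $C^{2,\alpha}$-Regularity of the Complex Monge-Amp\`ere Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

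\begin{document}

\begin{abstract}
We show that a plurisubharmonic solution of
\[
\det(u_{\bar kj})=f,\qquad 0<f\in C^\alpha,
\]
is $C^{2,\alpha}$ as soon as $\Delta u\in L^{n(n-1)}$. No smaller exponent will do. The proof rests on a complex version of Caffarelli's localization theorem: a H\"older continuous solution is $C^{2,\alpha}$ wherever it lies strictly below a plurisubharmonic function with the same boundary values. We determine exactly which moduli of continuity can replace the H\"older condition. As applications, we obtain interior regularity for zero boundary data on Lipschitz pseudoconvex domains, and regularity of H\"older continuous solutions outside a closed null set.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $n\ge2$, $0<\alpha<1$, and $B_r$ is the ball of radius $r$ about the origin of $\C^n$. Our first result is the following.

\begin{thm}\label{sob}
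Let $u$ be a plurisubharmonic function with $\Delta u\in L^{n(n-1)}(B_1)$ such that
\begin{equation}\label{CMA}
\det(u_{\bar kj})=f
\end{equation}
almost everywhere in $B_1$. Assume that $f>0$ and
\[
\norm{\log f}_{C^\alpha(B_1)}\le\Lambda,\qquad
\norm{u}_{L^1(B_1)}+\norm{\Delta u}_{L^{n(n-1)}(B_1)}\le\Lambda .
\]
Then $u\in C^{2,\alpha}(\ol{B_{1/2}})$ and $\norm{u}_{C^{2,\alpha}(\ol{B_{1/2}})}\le C(n,\alpha,\Lambda)$.
\end{thm}

The exponent is optimal. B\l ocki's function $(1+|z_1|^2)|z'|^{2-2/n}$, where $z'=(z_2,\dots,z_n)$, solves \eqref{CMA} with a smooth positive $f$, and its Laplacian is in $L^p_{\rm loc}$ for all $p<n(n-1)$; see \cite{BD}.

We derive Thm.~\ref{sob} from a theorem in which no derivative of $u$ is controlled. From now on, a \emph{solution} is a continuous plurisubharmonic (psh) function satisfying \eqref{CMA} in the sense of Bedford and Taylor. A \emph{modulus} is a continuous, concave, strictly increasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$, and $u$ \emph{has modulus} $\omega$ if $|u(y)-u(z)|\le\omega(|y-z|)$. We call $\omega$ \emph{admissible} if
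\begin{equation}\label{wiener}
\int_0\frac{ds}{s\,\log\big(1/\omega^{-1}(s)\big)}=\infty .
\end{equation}
Every H\"older modulus $Cr^\gamma$, $0<\gamma\le1$, is admissible. A modulus that equals $\exp(-|\log r|^\theta)$ near $0$, with $0<\theta<1$, is not.

\begin{thm}\label{main}
Let $\Omega\subset\C^n$ be a bounded domain, and let $u\in C(\ol\Omega)$ be a solution in $\Omega$ with $\norm{\log f}_{C^\alpha(\Omega)}\le\Lambda$. Assume that $u$ has an admissible modulus $\omega$. Let $h\in C(\ol\Omega)$ be psh in $\Omega$, with $h\le u$ on $\partial\Omega$. Then
\[
u\in C^{2,\alpha}_{\rm loc}(\{u<h\}).
\]
More precisely, suppose that $|u|$, $|h|$ and $\diam\Omega$ are at most $\Lambda$, and that
\[
h(x_0)-u(x_0)\ge\delta>0,\qquad \dist\big(\{u\le h-\delta/2\},\partial\Omega\big)\ge d>0 .
\]
Then $\norm{u}_{C^{2,\alpha}(B_r(x_0))}\le1/r$, where $r>0$ depends only on $n,\alpha,\Lambda,\omega,\delta,d$.
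\end{thm}

Condition \eqref{wiener} is also necessary, even for $f=1$ and $h=0$.

\begin{thm}\label{sharp}
Let $\omega$ be a modulus that is not admissible. Then there are a bounded domain $\Omega\subset\C^n$ and a solution $u\in C(\ol\Omega)$ of $\det(u_{\bar kj})=1$ such that $u=0$ on $\partial\Omega$, $u$ has modulus $C\omega$ for some $C$, and $u\notin C^2(\Omega)$.
\end{thm}

Thm.~\ref{main} has three further consequences.

\begin{cor}\label{cor}
Let $u$ be a solution in a bounded domain $\Omega$, with $\norm{\log f}_{C^\alpha(\Omega)}<\infty$.

i) Suppose that $\Omega$ is pseudoconvex with Lipschitz boundary (for instance, convex), and that $u\in C(\ol\Omega)$ vanishes on $\partial\Omega$. Then $u\in C^{2,\alpha}_{\rm loc}(\Omega)$. If $f$ is smooth in $\Omega$, so is $u$.

ii) Suppose that $u$ has an admissible modulus. Then $u$ is $C^{2,\alpha}_{\rm loc}$ outside a relatively closed set $\Sigma$ of Lebesgue measure zero. In each ball $B\Subset\Omega$, the smallest such $\Sigma$ equals $\{u=U\}$, where $U$ is the maximal psh function in $B$ with $U=u$ on $\partial B$.

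iii) Suppose that $u\in C^1(\Omega)$ and $|Du(y)-Du(z)|=o(|y-z|^{1-2/n})$ as $|y-z|\to0$, locally uniformly. Then $u\in C^{2,\alpha}_{\rm loc}(\Omega)$. In particular, every $C^1$ solution in a domain of $\C^2$ is $C^{2,\alpha}_{\rm loc}$.
\end{cor}

For H\"older continuous $f$, Dinew, Zhang and Zhang \cite{DZZ} proved that $C^{1,1}$ solutions are $C^{2,\alpha}$. Y.~Wang \cite{W} obtained a H\"older estimate for $D^2u$ from a bound on $\sup\Delta u$; this is the result that Thm.~\ref{sob} extends. Li, Li and Zhang \cite{LLZ} needed only $u\in C^{1,\beta}$ with $\beta$ close to $1$. To our knowledge, the strongest earlier result is that of Deng, Hu, Huang, Liu, Sheng and Zhang \cite{DH}, who reached every $\beta>1-2/n$. Their regularity statement is contained in Cor.~\ref{cor} iii). In terms of the Laplacian, it covers $\Delta u\in L^p$ for $p>n^2$. The range $p>n(n-1)$ was known for $f\in C^{1,1}$, by B\l ocki and Dinew \cite{BD}. At $p=n(n-1)$, Collins and Mooney \cite{CM} excluded analytic curves from the minimum set, and they proved endpoint regularity for the real equation. Global $C^{2,\alpha}$ estimates were obtained recently by Li, Wang and Zheng \cite{LWZ} on compact K\"ahler manifolds, and by Huang and Zhang \cite{HZ} on strongly pseudoconvex domains.

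For the real equation, the counterpart of Thm.~\ref{main} is due to Caffarelli \cite{Caf}. In the complex case, Hu and Sheng \cite{HS} proved interior estimates under a quadratic lower bound; see also the Liouville theorem of Chu and Liu \cite{CL}. B\l ocki asked whether zero boundary data on a bounded hyperconvex domain, together with a smooth positive density, force interior smoothness (\cite[Question 23]{DGZ}; see \cite{Bl} for earlier work on convex domains). J.~Wang and W.~Wang \cite{WW} gave a counterexample that is not Dini continuous, as well as a bounded, nowhere differentiable weak solution of $\det(u_{\bar kj})=1$. Thm.~\ref{main} and Thm.~\ref{sharp} locate the exact threshold in B\l ocki's question, and Cor.~\ref{cor} i) answers it positively for Lipschitz domains.

Our proof uses no convexity and no affine renormalization of sections. We first show that if a strictly psh function nearly touches $u$ from below, then $u$ is regular near that point, with bounds that are polynomial in the strictness. This regularity leaves room to bend the lower function and push it further up. Condition \eqref{wiener} says that the sum of the successive pushes diverges.

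Several tools come from earlier work. Comparison with a strictly psh function at a contact point is central in \cite{DH}, and approximation through mollified boundary data is used in \cite{LLZ,CL}. An auxiliary flow is applied to H\"older densities in \cite{LWZ}, and our test function along the flow is a weighted form of the one in \cite{ST}. Kiselman's transform is combined with a stability estimate as in \cite{DDG}. The example in Thm.~\ref{sharp} applies the partial Legendre transform and the harmonic kernel used in \cite{WW} to the potential of a Lebesgue spine.

\section{The Proof of Thm.~\ref{main}}

We write $\ddb u$ for the matrix $(u_{\bar kj})$. Fix a smooth radial probability density $\eta$ with $\{\eta>0\}=B_1$. A Greek subscript on a function, as in $u_\rho$, denotes convolution with $\rho^{-2n}\eta(\cdot/\rho)$. For psh $u$, the functions $u_\rho$ are psh and decrease to $u$ as $\rho\downarrow0$.

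We use the comparison principle and the convergence theorems of \cite{BT,BT2} freely, together with the following facts.

\smallskip
(F1) If $u,v$ are solutions in an open set $O\subset B_r$, continuous on $\ol O$, with right-hand sides $f,g$, then by comparison
\[
\sup_O|u-v|\le\sup_{\partial O}|u-v|+r^2\sup_O|f^{1/n}-g^{1/n}| .
\]

(F2) For continuous $f$, a solution is a viscosity solution, and $(\det\ddb u_\rho)^{1/n}\ge(f^{1/n})_\rho$; see \cite{BT,EGZ}.

(F3) The Dirichlet problem in a ball has a solution for continuous data. If the boundary values are $C^\gamma$ and $f^{1/n}\in C^{\gamma/2}$, with $0<\gamma<1$, the solution has a corresponding $C^{\gamma/2}$ bound \cite{BT}. It is smooth up to the boundary if the data are smooth and $f>0$ \cite{CKNS}.

(F4) Let $u$ be a solution and $\psi$ a psh function in $B_2$, both continuous on $\ol{B_2}$, with $\psi\le u$ on $\partial B_2$. Then \cite[Thm.~1.1]{GKZ}
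\[
\sup_{B_2}(\psi-u)\le C(n,\sup f)\,\norm{(\psi-u)_+}_{L^1(B_2)}^{1/(n+2)} .
\]

(F5) Let $\varphi$ and $G$ be smooth near $\ol{B_1}$, with $\ddb\varphi>0$ and $G=\log\det\ddb\varphi$ near $\partial B_1$. Then the problem
\begin{equation}\label{flow}
\partial_sv=\log\det\ddb v-G\ \text{ in }B_1\times(0,1],\qquad
v=\varphi\ \text{ if }s=0\text{ or }|z|=1,
\end{equation}
has a solution with $\ddb v>0$. It is smooth in $B_1\times(0,1]$, and $v,\partial_sv,D^2v$ are continuous on the closure. This is a case of the theorem of Hou and Li \cite{HL}. Its compatibility conditions hold because $\varphi$ is stationary near $\partial B_1$, and $\varphi+C(|z|^2-1)$ is the required subsolution.

(F6) There are $\eps_1,C>0$, depending only on $n$, with the following property. Let $P$ be a real quadratic polynomial with $\frac12I\le\ddb P\le2I$. If $v$ solves $\det\ddb v=\det\ddb P$ in $B_1$ and $|v-P|\le\eps\le\eps_1$, then $\norm{v-P}_{C^3(B_{1/2})}\le C\eps$. This is Savin's theorem \cite{Sav}, followed by the Schauder estimates for the linear equation satisfied by $v-P$.

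\smallskip
The proof is organized around the following notion.

\begin{defn}
Let $t>0$. A \emph{$t$-barrier} for $u$ is a continuous function $\phi\ge0$ such that $u-t\phi-t|z|^2$ is psh.
\end{defn}

\begin{rem}
The function $u-t\phi$ lies below $u$ and has complex Hessian at least $tI$. It nearly touches $u$ where $\phi$ is small. The definition does not depend on the choice of origin. Since $u$ is psh, a $t$-barrier is also a $t'$-barrier for $0<t'<t$.
\end{rem}

We need three preparatory lemmas. The first is the interior estimate of Bedford and Taylor \cite{BT}, together with its parabolic version.

\begin{lem}\label{ball}
Let $\varphi$ be smooth on $\ol{B_1}$. We have $|D^2v|\le C(n)H$ for $|z|\le1/2$ in each of the following cases.

i) $v$ solves $\det\ddb v=c$ in $B_1$ for a constant $c>0$, $v=\varphi$ on $\partial B_1$, and $H=c^{1/n}+\norm{\varphi}_{C^2}$.

ii) $v$ is as in (F5), and $H=1+\norm{\varphi}_{C^2}+\norm{G}_{C^2}$.
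\end{lem}

\begin{proof}
For $e\in\C^n$ with $|e|\le2$, the holomorphic vector field $X(z)=e-(\sum_j z_j\bar e_j)z$ is tangent to $\partial B_1$. Its flow $\Psi^\theta$ therefore consists of automorphisms of the ball. The function $v^\theta=v\circ\Psi^\theta$ satisfies
\[
\det\ddb v^\theta=|\det(\Psi^\theta)'|^2\,(\det\ddb v)\circ\Psi^\theta ,
\]
so it solves a problem of the same kind. Its data are the boundary values and, respectively, the $n$-th root of the right-hand side or the function $G$. They differ from the data of $v$ by $O(H|\theta|)$, and their averages over $\pm\theta$ differ by $O(H\theta^2)$. By comparison and the concavity of $\det^{1/n}$ and $\log\det$,
\[
|v^\theta-v|\le CH|\theta|,\qquad v^\theta+v^{-\theta}-2v\le CH\theta^2 .
\]
If $|z|\le1/2$, every unit vector equals $X(z)$ for some such $e$. Hence $|Dv|\le CH$ and $D^2v\le CH\cdot I$ there. The lower bound follows from $\Delta v\ge0$.
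\end{proof}

The second lemma is the standard Schauder-type consequence of Savin's theorem.

\begin{lem}\label{flat}
There is $\delta_0=\delta_0(n,\alpha)>0$ such that every solution in $B_1$ with $|u-|z|^2|\le\delta_0$ and $\norm{f-1}_{C^\alpha(B_1)}\le\delta_0$ satisfies $\norm{u}_{C^{2,\alpha}(B_{1/2})}\le C(n,\alpha)$.
\end{lem}

\begin{proof}
Fix $x\in B_{1/2}$ and put $r_k=\theta^k/4$. We construct quadratic polynomials $P_k$ with
\[
\det\ddb P_k=f(x),\qquad \tfrac12I\le\ddb P_k\le2I,\qquad |u-P_k|\le\delta r_k^{2+\alpha}\ \text{ in }B_{r_k}(x),
\]
starting from $P_0=|z|^2+(f(x)^{1/n}-1)|z-x|^2$. Given $P_k$, let $v$ solve $\det\ddb v=f(x)$ in $B_{r_k}(x)$ with boundary values $u$. By (F1), $|u-v|\le C\delta_0r_k^{2+\alpha}$. Thus (F6) applies after rescaling, and the second order Taylor polynomial $P_{k+1}$ of $v$ at $x$ satisfies
\[
|D^2(P_{k+1}-P_k)|\le C\delta r_k^\alpha,\qquad
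|u-P_{k+1}|\le C(\delta\theta^3+\delta_0)r_k^{2+\alpha}\ \text{ in }B_{r_{k+1}}(x).
\]
The induction closes if we choose $\theta$, then $\delta$, then $\delta_0$ small. Such approximations at every $x\in B_{1/2}$ give the $C^{2,\alpha}$ bound.
\end{proof}

The point of the third lemma is that all bounds are powers of $K$.

\begin{lem}\label{poly}
Let $m=720n/\alpha$, and let $K$ be sufficiently large in terms of $n,\alpha,\Lambda$. Let $u$ be a solution in $B_{1/K}$ with $|u|\le\Lambda$ and $\norm{\log f}_{C^\alpha}\le\Lambda$. Suppose that a smooth function $v$ satisfies
\[
|\Delta v|\le K,\qquad|u-v|\le K^{-m}\qquad\text{in }B_{1/K}.
\]
Then $\norm{u}_{C^{2,\alpha}(B_{K^{-m}})}\le K^m$, and $\ddb u\ge K^{-m}I$ in $B_{K^{-m}}$.
\end{lem}

\begin{proof}
Put $K_1=K^{10n}$, $r=K_1^{-24/\alpha}$ and $\eps=K^{-m}=r^3$. Write $v$ as the Newtonian potential of $\mathbf 1_{B_{1/K}}\Delta v$ plus a harmonic function, which is bounded by $C$. The second derivatives of the mollified Newtonian kernel are $O((|z|+\eps)^{-2n})$. Hence, in $B_{1/(4K)}$,
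\[
|D^2v_\eps|\le C\big(K\log(1/\eps)+K^2\big)\le K^3,\qquad |v_\eps-u|\le CK\eps^2+\eps\le2\eps .
\]
Let $\psi$ be the smooth solution of $\det\ddb\psi=f(0)$ in $B_r$ with boundary values $v_\eps$. By (F1), $|\psi-u|\le Cr^{2+\alpha}$. Subtracting an affine function and rescaling, we get $|D^2\psi|\le CK^3$ in $B_{r/2}$ from Lem.~\ref{ball}. So $g=\ddb\psi$ satisfies $K_2^{-1}I\le g\le K_2I$ there, with $K_2=K^{3n}$.

Next we localize Calabi's estimate, as in \cite{SW}. Let $\Gamma$ denote the Christoffel symbols of the Ricci-flat metric $g$, and let $\Theta=|\Gamma|_g^2$. Then (see \cite{PSS})
\[
\Delta_g\Theta=|\nabla\Gamma|_g^2+|\ol\nabla\Gamma|_g^2,\qquad \Delta_g\tr g\ge K_2^{-1}\Theta .
\]
Take a standard cutoff $\chi$ supported in $B_{r/2}$ and equal to $1$ in $B_{r/4}$. Since $|\partial\Theta|_g^2\le2\Theta\Delta_g\Theta$, we have $\Delta_g(\chi^2\Theta)\ge-CK_2r^{-2}\Theta$. Thus $\chi^2\Theta+CK_2^2r^{-2}\tr g$ is $g$-subharmonic, and $\Theta\le CK_2^3r^{-2}$ in $B_{r/4}$. It follows that $|D\Delta\psi|\le CK_2^3/r$ there. The Schauder estimate for the Laplacian now gives
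\[
[D^2\psi]_{C^{1/2}(B_{r/8})}\le K_1r^{-1/2}.
\]

Let $P$ be the second order Taylor polynomial of $\psi$ at $0$, and let $R=r^{1+\alpha/4}$. In $B_R$,
\[
|u-P|\le K_1r^{-1/2}R^{5/2}+Cr^{2+\alpha}\le CK_1r^{\alpha/8}R^2=CK_1^{-2}R^2 .
\]
Choose a complex linear map $T$ with $\ddb(P\circ T)=K_1^{-1}R^2I$. Then $B_{R/K_1}\subset T(B_1)\subset B_R$. The function
\[
\wt u=|z|^2+K_1R^{-2}(u-P)\circ T
\]
is a solution in $B_1$ with right-hand side $f\circ T/f(0)$, and $|\wt u-|z|^2|\le C/K_1$. By Lem.~\ref{flat}, $\norm{\wt u}_{C^{2,\alpha}(B_{1/2})}\le C$, and so $\ddb\wt u\ge I/C$ in $B_{1/2}$. On $B_{R/(2K_1)}$ this gives $\ddb u\ge I/(CK_1)$ and $\norm{u-P}_{C^{2,\alpha}}\le CK_1^2/R$. Finally, $\norm{P}_{C^{2,\alpha}(B_R)}\le CR^{-2}$ because $|P|\le C$ in $B_R$. These bounds imply the lemma.
\end{proof}

The next lemma is the heart of the proof.

\begin{lem}\label{key}
There are $N=N(n,\alpha)\ge1$ and $t_*=t_*(n,\alpha,\Lambda)>0$ with the following property. Let $u$ be a solution in $B_4$ with $|u|\le\Lambda$ and $\norm{\log f}_{C^\alpha}\le\Lambda$. Let $0<t\le t_*$, $\ell=\log(1/t)$ and $N\ell\le M\le1/t$, and suppose that
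\begin{equation}\label{mod}
|u(y)-u(z)|\le t^N\quad\text{whenever }|y-z|\le e^{-M}.
\end{equation}
If $u$ has a $t$-barrier $\phi$ in $B_4$ with $\phi(0)\le a:=\ell/M$, then
\[
\norm{u}_{C^{2,\alpha}(B_{t^N})}\le t^{-N}\qquad\text{and}\qquad\ddb u\ge t^NI\ \text{ in }B_{t^N}.
\]
\end{lem}

\begin{proof}
Put $N_1=400n^3$ and $N=2mN_1$, with $m$ from Lem.~\ref{poly}. Constants $C$ depend only on $n,\alpha,\Lambda$, and $t$ is small in terms of these. Note that $a\ge t$. Let $r=t^{8(n+2)}$, so that $e^{-M}<r$.

\medskip
\emph{Step 1. From a point to a ball.} We construct a continuous psh function $w'$ such that
\begin{equation}\label{spread}
w'+\tfrac t2|z|^2\le u\ \text{ in }B_2,\qquad u-w'\le4ta\ \text{ in }B_{rt^6}.
\end{equation}

For a continuous psh function $\psi$ in $B_4$ and $z\in B_3$, set
\[
\psi^*(z,\tau)=\max_{|y-z|\le e^\tau}\psi(y),\qquad
\hat\psi(z)=\min_{-M\le\tau\le\log r}\Big\{\psi^*(z,\tau)+\frac tM(\log r-\tau)\Big\}.
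\]
The function $\psi^*(z,\re\zeta)$ is psh in $(z,\zeta)$. In particular, the nondecreasing function $\tau\mapsto\psi^*(z,\tau)$ is convex. By Kiselman's minimum principle \cite{Kis}, the continuous function $\hat\psi$ is psh.

Taking $\tau=-M$ and using \eqref{mod}, we find $u\le\hat u\le u+2t$. Let $\eps=\sqrt r$. Since $u\le u_\eps$ and $|Du_\eps|\le C/\eps$, the choice $\tau=\log r$ gives $\hat u\le u_\eps+C\eps$. Also $\int_{B_2}(u_\eps-u)\le C\eps$ by Fubini's theorem. Hence $\norm{\hat u-u}_{L^1(B_2)}\le C\sqrt r$.

The function $w=u-t\phi-t|z|^2$ is psh, with $w\le u-t|z|^2$ and $w(0)\ge u(0)-ta$. The first inequality implies $\hat w\le\hat u-t|z|^2+4tr$ in $\ol{B_2}$. So the psh functions
\[
\psi_1=\tfrac12(\hat u+w),\qquad\psi_2=\hat w+\tfrac t2|z|^2-4tr
\]
are at most $\hat u$ in $B_2$, and at most $u$ on $\partial B_2$. By (F4),
\[
\psi_1,\psi_2\le u+Ct^4\le u+t^3\quad\text{in }B_2 .
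\]
Thus $w'=\hat w-4tr-t^3$ satisfies the first part of \eqref{spread}.

The bound for $\psi_1(0)$ gives $\hat u(0)\le u(0)+ta+2t^3\le u(0)+2ta$. Since $u^*(0,\tau)\ge u(0)$, a minimizing $\tau$ in the definition of $\hat u(0)$ satisfies $\log r-\tau\le2aM=2\ell$. Therefore
\[
w\le u\le u(0)+2ta\quad\text{in }B_{rt^2}.
\]
Fix $y\in B_{rt^6}$, and let $\tau_1=\log(rt^6)$ and $\tau_2=\log(rt^3)$. Then
\[
u(0)-ta\le w(0)\le w^*(y,\tau_1)\le w^*(y,\tau_2)\le u(0)+2ta .
\]
By convexity, the slope of $w^*(y,\cdot)$ to the left of $\tau_1$ is at most $3ta/(3\ell)=t/M$. So the minimum defining $\hat w(y)$ is attained at some $\tau\ge\tau_1$, and
\[
\hat w(y)\ge w(0)\ge u(y)-3ta .
\]
Since $4tr+t^3\le ta$, this proves \eqref{spread}.

\medskip
\emph{Step 2. An auxiliary flow.} Let $F=\log f$, $\rho=e^{-M}$ and $\kappa=e^{-N}/2$. Fix $\sigma=\sigma(n,\alpha,\Lambda)\in(0,1)$ with $\Lambda\sigma^\alpha\le\kappa/2$. We have $\rho\le\sigma$ and $u\le u_\rho\le u+t^N$. Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ in $B_{1/2}$, and put
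\[
G=\chi F_\sigma+(1-\chi)\log\det\ddb u_\rho .
\]
By (F2), $\log\det\ddb u_\rho\ge F-\kappa/2$. Since $|F_\sigma-F|\le\kappa/2$, it follows that
\begin{equation}\label{G}
F-\kappa/2\le G\le\log\det\ddb u_\rho+\kappa .
\end{equation}
Let $v$ solve \eqref{flow} with $\varphi=u_\rho$. Write
\[
\dot v=\partial_sv,\qquad L\psi=\tr\big((\ddb v)^{-1}\ddb\psi\big),\qquad
\Box=\partial_s-L,\qquad S=\tr\big((\ddb v)^{-1}\big).
\]
We claim that
\begin{equation}\label{speed}
-\kappa s\le v-u_\rho\le\kappa s+t^N,\qquad-\kappa\le\dot v\le n+\frac{v-u_\rho}{s}.
\end{equation}
We have $\Box\dot v=0$, and $\dot v\ge-\kappa$ on the parabolic boundary by \eqref{G}. This gives both lower bounds. Suppose that $v-u-\kappa s$ had a maximum off the parabolic boundary. At that point $\dot v\ge\kappa$, whereas (F2) and \eqref{G} give $\dot v\le F-G\le\kappa/2$. Hence $v\le u+\kappa s+t^N$. Finally, $s\dot v-(v-u_\rho)-ns$ is nonpositive on the parabolic boundary, and applying $\Box$ to it gives $-Lu_\rho\le0$. This proves \eqref{speed}.

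Since $|D^ku_\rho|\le C\rho^{-k}$ for $k\le4$ and $\det\ddb u_\rho\ge1/C$, we have $\norm{G}_{C^2}\le C\rho^{-4n-2}$. By \eqref{speed}, $\det\ddb v\ge1/C$. Lem.~\ref{ball} then gives $S\le C\rho^{-(4n+2)(n-1)}$ for $|z|\le1/2$, and so
\begin{equation}\label{rough}
\log S\le4n^2M\quad\text{in }\ol{B_{1/2}}\times[0,1].
\end{equation}

We also need the parabolic Schwarz lemma. At a point where $\ddb v$ is diagonal with eigenvalues $\lambda_i$, differentiating \eqref{flow} twice yields
\[
\Box S=\sum_i\frac{G_{\bar ii}}{\lambda_i^2}-\sum_{i,j,k}\frac{|v_{\bar ijk}|^2}{\lambda_i^2\lambda_j\lambda_k}.
\]
By the Cauchy--Schwarz inequality,
\[
\sum_k\frac{|S_k|^2}{\lambda_k}\le S\sum_{i,k}\frac{|v_{\bar iik}|^2}{\lambda_i^3\lambda_k}.
\]
Since $G=F_\sigma$ in $B_{1/2}$, we conclude that
\begin{equation}\label{schwarz}
\Box\log S\le CS\quad\text{in }B_{1/2}\times(0,1].
\end{equation}

\medskip
\emph{Step 3. A weighted estimate at small times.} Put $A=64n^2M$ and
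\[
W=\frac{u_\rho-w'_\rho}{t}-\frac{|z|^2}4,\qquad
\wt W=\frac{v+\kappa s-w'_\rho}{t}-\frac{|z|^2}4 .
\]
By \eqref{spread} and \eqref{speed}, and since $w'_\rho\ge w'$ is psh,
\begin{equation}\label{weight}
\wt W\ge W\ge\frac{|z|^2}4,\qquad\Box\wt W\ge\frac S4-\frac nt,\qquad W\le5a\ \text{ in }B_{rt^6}.
\end{equation}
Define
\[
s_k=e^{-Nk}t^3,\qquad c_k=3\ell+(n+5)k,\qquad k_*=\lceil\ell/2\rceil,
\]
\[
v^{(0)}=u_\rho+t^3|z|^2,\qquad v^{(k+1)}=v(\cdot,s_k).
\]
Then $2t^N\le s_{k_*}\le t^{N/2+3}$. So \eqref{speed} gives $|v-u_\rho|\le s_{k+1}$ whenever $s\le s_k$ and $k<k_*$. In particular, $|v^{(k)}-u_\rho|\le s_k$ for $0\le k\le k_*$. We claim that
\begin{equation}\label{ind}
\ddb v^{(k)}\ge e^{-c_k-AW}I\quad\text{in }B_{1/2},\qquad0\le k\le k_* .
\end{equation}

This is clear for $k=0$. Assume it for some $k<k_*$. On $\ol{B_{1/2}}\times[0,s_k]$ consider
\[
Y=\log S-c_k-A\wt W,\qquad Q=sY+v^{(k)}-v .
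\]
On this cylinder $|v^{(k)}-v|\le2s_k$. Also $A(\wt W-W)\le2At^2\le1$, because $M\le1/t$.

We show that $sY\le ns_k$ at a maximum point of $Q$. We may suppose that $s>0$ and $Y>0$ there. By \eqref{rough} and \eqref{weight}, $Y\le0$ when $|z|=1/2$. So the point lies off the parabolic boundary, and $\Box Q\ge0$. Moreover $S\ge e^{c_k}\ge t^{-3}$. Since $A\ge\ell$ is large, \eqref{schwarz} and \eqref{weight} give
\[
\Box Y\le CS-A\Big(\frac S4-\frac nt\Big)\le0 .
\]
By the induction hypothesis, $Lv^{(k)}\ge Se^{-c_k-AW}\ge e^Y$. Therefore
\[
0\le\Box Q=Y+s\,\Box Y-Lv^{(k)}-\dot v+n\le Y-e^Y+1+n ,
\]
and $Y\le\sqrt{2n}\le n$, as asserted.

Consequently $Q\le(n+2)s_k$ on the whole cylinder, and $Y\le n+4$ at $s=s_k$. Hence $\log S(\cdot,s_k)\le c_{k+1}+AW$, which implies \eqref{ind} for $k+1$.

\medskip
\emph{Step 4. Conclusion.} Let $V=v^{(k_*)}$. In $B_{rt^6}$ we have $AW\le320n^2\ell$, and $c_{k_*}\le(n+8)\ell$. So \eqref{ind} gives $\ddb V\ge t^{320n^2+n+8}I$ there. By \eqref{speed}, $\dot v\le n+1$ at time $s_{k_*-1}$, whence $\det\ddb V\le C$. With $K=t^{-N_1}$ we obtain
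\[
0\le\Delta V\le K,\qquad|V-u|\le s_{k_*}+t^N\le t^{N/2}=K^{-m}\qquad\text{in }B_{1/K}.
\]
The lemma now follows from Lem.~\ref{poly}.
\end{proof}

We can now finish the proof of Thm.~\ref{main}. It is enough to prove the quantitative statement. Replacing $z$ by $\min\{1,d/4\}z$ and enlarging $\Lambda$, we may assume that $d\ge4$. Multiplying $\omega$ by a constant does not affect \eqref{wiener}, so we may also assume that $\omega(r)\ge r$ on $[0,1]$. Let $Z=\{u\le h-\delta/2\}$.

Fix a small $t_0\le t_*$ with $t_0\Lambda^2\le\delta/2$, and define
\[
t_{j+1}=t_j^{4N},\qquad\ell_j=\log\frac1{t_j},\qquad M_j=\log\frac1{\omega^{-1}(t_j^N)}\ge N\ell_j .
\]
Then \eqref{mod} holds for $t=t_j$ and $M=M_j$. Put $a_j=\ell_j/M_j$ if $M_j\le1/t_j$, and $a_j=0$ otherwise. The part of the integral \eqref{wiener} over $[t_{j+1}^N,t_j^N]$ is at most $4N^2\ell_j/M_j$. The discarded terms $\ell_j/M_j$ add up to at most $\sum_jt_j\ell_j<\infty$. Hence
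\begin{equation}\label{div}
\sum_ja_j=\infty .
\end{equation}

We construct $t_j$-barriers $\phi_j$ in $\Omega$ such that
\begin{equation}\label{inv}
\{\phi_j\le\phi_j(x_0)\}\subset Z,\qquad\phi_j(x_0)=\phi_0(x_0)-\sum_{i<j}a_i ,
\end{equation}
and we stop at the first $j$ for which
\begin{equation}\label{stop}
\norm{u}_{C^{2,\alpha}(B_{t_j^N/2}(x_0))}\le t_j^{-N}.
\end{equation}
To start, let $\psi=u-h-t_0|z-x_0|^2$ and $\phi_0=(\psi-\min_{\ol\Omega}\psi)/t_0$. This is a $t_0$-barrier because $h$ is psh. It satisfies \eqref{inv}, and $\phi_0(x_0)\le C/t_0$.

Suppose that $\phi_j$ is given and \eqref{stop} fails. If $a_j=0$, take $\phi_{j+1}=\phi_j$. If $a_j>0$, then $\phi_j(x_0)>a_j$, since otherwise Lem.~\ref{key} would give \eqref{stop}. So $E=\{\phi_j\le a_j\}$ is a compact, possibly empty, subset of $Z$, and Lem.~\ref{key} applies at each of its points. We deduce that $\dist(x_0,E)>t_j^N/2$, and that $\ddb u\ge t_j^NI$ in the $t_j^N$-neighborhood of $E$.

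Choose a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $E$ and supported in the $t_j^N/2$-neighborhood of $E$, such that $|D^2\chi|\le C(n)t_j^{-2N}$. Set
\[
\phi_{j+1}=\phi_j+a_j\chi-a_j .
\]
Then $\phi_{j+1}\ge0$, and \eqref{inv} persists because $\chi\ge0=\chi(x_0)$. With $\theta=t_{j+1}/t_j\le1/2$, we have
\[
u-t_{j+1}\phi_{j+1}-t_{j+1}|z|^2
=\theta\big(u-t_j\phi_j-t_j|z|^2\big)+\big[(1-\theta)u-t_{j+1}a_j\chi\big]+t_{j+1}a_j .
\]
The function in square brackets is psh, since $\frac12t_j^N\ge C(n)t_j^{2N}$ for small $t_0$. Thus $\phi_{j+1}$ is a $t_{j+1}$-barrier.

Barriers are nonnegative. By \eqref{div} and \eqref{inv}, the construction must therefore stop, after a number of steps bounded in terms of $n,\alpha,\Lambda,\omega,\delta,d$. Then \eqref{stop} is the estimate of Thm.~\ref{main}. \qed

\section{The Proof of Thm.~\ref{sob}}

Let $p=n(n-1)$. The following lemma supplies the function $h$ required by Thm.~\ref{main}. Its proof uses the correspondence between Jensen measures and positive currents (cf.\ \cite{DS}), which we derive in the form we need.

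\begin{lem}\label{strict}
Let $u$ be a solution near $\ol{B_1}$, with $f$ continuous and positive and $\Delta u\in L^p$. Then there is a psh function $h\in C^\infty(\ol{B_1})$ with $h\le u$ on $\partial B_1$ and $h(0)>u(0)$.
\end{lem}

\begin{proof}
For $\varphi\in C(\partial B_1)$ and a continuous Hermitian matrix field $H$ on $\ol{B_1}$, put
\[
\mathcal P(\varphi,H)=\inf\big\{\psi(0):\ \psi\in C^\infty(\ol{B_1}),\ \psi\ge\varphi\text{ on }\partial B_1,\ -\ddb\psi\ge H\big\}.
\]
This is finite by the maximum principle, and it is sublinear. Suppose that the lemma fails. Then $\mathcal P(-u,0)\ge-u(0)$. By the Hahn--Banach theorem there is a linear functional $\mathcal L\le\mathcal P$ with $\mathcal L(-u,0)\ge-u(0)$. It is positive, since $\mathcal P(\varphi,H)\le0$ when $\varphi\le0$ and $H\le0$. Hence
\[
\mathcal L(\varphi,H)=\int\varphi\,d\mu+\int\tr(TH)\,d\nu ,
\]
where $\mu$ and $\nu$ are positive measures on $\partial B_1$ and $\ol{B_1}$, and $T\ge0$ is a measurable matrix field of trace $1$. Write $L\psi=\tr(T\ddb\psi)$. From $\mathcal P(\pm\psi,\mp\ddb\psi)\le\pm\psi(0)$ we get
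\begin{equation}\label{green}
\int L\psi\,d\nu=\int\psi\,d\mu-\psi(0)\qquad\text{for all }\psi\in C^\infty(\ol{B_1}).
\end{equation}

We test \eqref{green} with several functions. The choices $1$ and $|z|^2$ show that $\mu$ and $\nu$ have mass $1$. Since $\int u\,d\mu\le u(0)$, the choice $u_\delta$ gives
\begin{equation}\label{null}
0\le\int Lu_\delta\,d\nu\to0\qquad\text{as }\delta\to0 .
\end{equation}
Let $D=\{\frac14\le|z|\le\frac34\}$ and $D'=\{\frac13\le|z|\le\frac23\}$. A function equal to $1$ in $B_{1/3}$ and to $0$ outside $B_{2/3}$ shows that $\nu(D')>0$. Finally, $\log(|z-y|^2+\eps^2)$ is psh, and its complex Hessian is at least $(2\eps)^{-2}I$ in $B_\eps(y)$. This gives
\[
\nu(B_\eps(y))\le C\eps^2\qquad\text{for }\tfrac18\le|y|\le1,\quad0<\eps<1 .
\]

By the last bound, Jensen's inequality and Fubini's theorem, every $g\in L^p(B_1)$ satisfies
\[
\norm{g_\eps}_{L^p(D,\nu)}\le C\eps^{(2-2n)/p}\norm{g}_{L^p(B_1)}=C\eps^{-2/n}\norm{g}_{L^p(B_1)}\qquad(\eps<1/8).
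\]
Splitting $\Delta u$ into a bounded function and one of small $L^p$ norm, we obtain the first of the estimates
\begin{equation}\label{small}
\norm{\Delta u_\eps}_{L^p(D,\nu)}=o(\eps^{-2/n}),\qquad\norm{u_\eps-u}_{L^p(D,\nu)}=o(\eps^{2-2/n}).
\end{equation}
The second follows from the first by Minkowski's inequality, because the formula for spherical means gives $0\le u_\eps-u\le C\int_0^{2\eps}\sigma\,\Delta u_\sigma\,d\sigma$.

Define a bilinear form in the gradients by $L(\psi\xi)=\psi L\xi+\xi L\psi+2\langle D\psi,D\xi\rangle$. It is nonnegative because $T\ge0$. Take a smooth cutoff $\chi$ supported in $D$ and equal to $1$ on $D'$. For $\delta<\eps$, let $\xi=u_\eps-u_\delta\ge0$. By \eqref{green},
\begin{align*}
0&=\int L(\chi^2\xi^2)\,d\nu=\int\big(\xi^2L(\chi^2)+8\chi\xi\langle D\chi,D\xi\rangle+2\chi^2\xi L\xi+2\chi^2\langle D\xi,D\xi\rangle\big)\,d\nu,\\
0&=\int L(\chi^2\xi)\,d\nu=\int\big(\xi L(\chi^2)+4\chi\langle D\chi,D\xi\rangle+\chi^2L\xi\big)\,d\nu .
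\end{align*}
Fix $\eps$ and let $\delta\to0$. Since $L\xi\ge-Lu_\delta$, the first identity and \eqref{null} give
\[
\int\chi^2\langle D\xi,D\xi\rangle\,d\nu\le C\int_D\xi^2\,d\nu+o(1).
\]
We insert this in the second identity and use \eqref{null} again. As $p\ge2$, we arrive at
\begin{equation}\label{upper}
\int_{D'}Lu_\eps\,d\nu\le C\norm{u_\eps-u}_{L^2(D,\nu)}=o(\eps^{2-2/n}).
\end{equation}

On the other hand, $\det\ddb u_\eps\ge c>0$ by (F2). Hence the least eigenvalue of $\ddb u_\eps$, and with it $Lu_\eps$, is at least $c(\Delta u_\eps)^{1-n}$. By \eqref{small}, for small $\eps$ we have $\Delta u_\eps\le\eps^{-2/n}$ on a subset of $D'$ of $\nu$-measure at least $\nu(D')/2$. So the left side of \eqref{upper} is at least $\frac c2\nu(D')\eps^{2-2/n}$, a contradiction.
\end{proof}

\begin{lem}\label{holder}
Under the hypotheses of Thm.~\ref{sob}, $u$ is a solution in $B_{0.9}$, and $\norm{u}_{C^\gamma(\ol{B_{0.9}})}\le C(n,\alpha,\Lambda)$ for some $\gamma=\gamma(n,\alpha)>0$.
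\end{lem}

\begin{proof}
The Calder\'on--Zygmund estimate gives $\norm{u}_{W^{2,p}(B_{0.99})}\le C$. Since $p\ge n$, we have $\det\ddb u_\eps\to f$ in $L^1(B_{0.95})$. Thus \eqref{CMA} holds in the Bedford--Taylor sense wherever $u$ is locally bounded in $B_{0.95}$. If $n\ge3$, then $p>n$, and the Sobolev embedding finishes the proof.

Let $n=2$. Choose small $\eps_j\downarrow0$ with $\norm{u_{\eps_{j+1}}-u_{\eps_j}}_{W^{2,2}(B_{0.95})}\le2^{-j}$. By Fubini's theorem there is $R\in(0.9,0.95)$ such that $u_{\eps_j}$ converges in $W^{2,2}(\partial B_R)$, with norms at most $C$. The sphere has dimension three, and $u_{\eps_j}\to u$ pointwise. Hence $\norm{u}_{C^{1/2}(\partial B_R)}\le C$.

Let $V$ be the solution in $B_R$ with right-hand side $f$ and boundary values $u$. By (F3) it satisfies the asserted H\"older bound, so it remains to show that $u=V$. For $c>0$, let $O$ be the open subset of $B_R$ where $u_\eps<V+c(|z|^2-R^2)$. Since $u_\eps\ge V$ on $\partial B_R$, the comparison principle gives
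\[
\int_O(f+c^2)\le\int_O\det\ddb u_\eps .
\]
Hence $|O|\to0$ as $\eps\to0$. But $O$ increases as $\eps$ decreases, so it is empty. Letting $\eps,c\to0$, we get $u\ge V$. In particular, $u$ is bounded in $B_R$ and satisfies \eqref{CMA} there in the Bedford--Taylor sense. By upper semicontinuity, $\limsup(u-V)\le0$ at $\partial B_R$. Comparison now gives $u\le V$.
\end{proof}

Suppose that Thm.~\ref{sob} fails for some $n,\alpha,\Lambda$. Then there are functions $u^{(i)}$ satisfying its hypotheses whose $C^{2,\alpha}(\ol{B_{1/2}})$ norms, possibly infinite, tend to infinity. By Lem.~\ref{holder} we may assume that $u^{(i)}\to u$ uniformly on $\ol{B_{0.9}}$, and that the right-hand sides converge uniformly. The limit $u$ is a solution in $B_{0.9}$ with a continuous positive right-hand side, and $\Delta u\in L^p$.

Let $x\in\ol{B_{1/2}}$. We apply Lem.~\ref{strict}, rescaled, in $B_{1/4}(x)$ and subtract a small constant. This gives a psh function $h$ with $h<u$ on $\partial B_{1/4}(x)$ and $h(x)>u(x)$. For all large $i$, Thm.~\ref{main} applies to $u^{(i)}$ and this $h$, with the same $\omega,\delta,d$. So these $u^{(i)}$ are bounded in $C^{2,\alpha}$ on a fixed neighborhood of $x$. Finitely many such neighborhoods cover $\ol{B_{1/2}}$. This contradiction proves Thm.~\ref{sob}. \qed

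\section{The Proof of Thm.~\ref{sharp}}

For small $s>0$ let $\mu(s)=1/\log(1/\omega^{-1}(s))$. This function is continuous and increasing, with $\mu(0+)=0$. Let $d\mu$ be its Stieltjes measure on an interval $(0,s_0]$. Since the integral \eqref{wiener} converges, Fubini's theorem shows that $\log s$ is integrable for $d\mu$. We fix $s_0\le1/4$ so small that
\[
\mu(s_0)\le\frac12,\qquad x_0:=\int\log\frac1{2s}\,d\mu(s)\le\frac12 .
\]

For $r>0$ and $q\in\R$, put $R=\sqrt{r^2+q^2}$ and $k(r,q)=-q\log(R-q)-R$. Then
\[
k_q=-\log(R-q),\qquad k_{qq}=\frac1R,\qquad k_r=-\frac{R+q}r ,
\]
so $k_{rr}+k_r/r+k_{qq}=0$. Define, for $r>0$,
\[
\Phi(r,p)=\frac{p^2}2-\frac{r^2}4+\int k(r,p-s)\,d\mu(s),\qquad U(r,x)=\max_{p\in\R}\big(xp-\Phi(r,p)\big).
\]
The function $\Phi(|z_1|,p)$ is harmonic in $(\C\setminus\{0\})\times\R$, and $\Phi_{pp}\ge1$. The maximum is attained at the unique $p=p(r,x)$ with $\Phi_p=x$. Hence $U$ is smooth, with $U_x=p$ and $U_r=-\Phi_r$. Since $0\le R+q\le r+2q_+$,
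\begin{equation}\label{Ur}
\frac r2\le-\Phi_r(r,p)\le\frac{r+1}2+\frac{p_+}r .
\end{equation}

Thus $U$ is increasing in $r$. It is at least $-\Phi(r,0)$, which stays bounded as $r\to0$. So $U(0,x):=\lim_{r\to0}U(r,x)$ is a finite convex function of $x$. By Dini's theorem, $U$ is continuous on $[0,\infty)\times\R$. Set
\[
v(z)=4U(|z_1|,\re z_2)+|z_3|^2+\dots+|z_n|^2 .
\]
For $z_1\ne0$, implicit differentiation of $\Phi_p=x$ gives
\[
v_{\bar22}=\frac1{\Phi_{pp}},\qquad v_{\bar21}=-\frac{2\Phi_{pz_1}}{\Phi_{pp}},\qquad
v_{\bar11}=-4\Phi_{z_1\bar z_1}+\frac{4|\Phi_{pz_1}|^2}{\Phi_{pp}} .
\]
Hence $\det\ddb v=-4\Phi_{z_1\bar z_1}/\Phi_{pp}=1$ and $\ddb v>0$ there. The hyperplane $\{z_1=0\}$ is removable for continuous psh functions, and their Monge-Amp\`ere measures do not charge it \cite{BT2}. So $v$ is a solution in $\C^n$ with $f=1$.

\begin{lem}\label{spine}
The function $U(0,\cdot)$ is constant on $[x_0,1]$ and takes strictly larger values on $(-\infty,x_0)$. On each bounded subset of $\{x\le1\}$, the function $U$ has modulus $C\omega$ for some $C$.
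\end{lem}

\begin{proof}
Let $r\le1/4$ be so small that $\omega(r)\le s_0$, and let $p\ge0$. For $s\le p$ we have $k_q(r,p-s)\ge\log(1/r)$. For $p<s\le s_0$ we have $k_q(r,p-s)\ge-\log(r+2s_0)\ge0$. Therefore
\[
\Phi_p(r,\omega(r))\ge\mu(\omega(r))\log(1/r)=1 ,
\]
and so
\begin{equation}\label{p}
p(r,x)\le\omega(r)\qquad\text{for }x\le1 .
\end{equation}
Also, $x_1(r):=\Phi_p(r,0)$ lies in $[0,x_0]$.

Let $U^-(r,x)=\sup_{p\le0}(xp-\Phi(r,p))$. By \eqref{Ur}, both $\Phi(\cdot,p)$ for $p\le0$ and $U^-(\cdot,x)$ are $1$-Lipschitz on $(0,1]$, so they extend to $r=0$. If $x\le x_1(r)$, then $U=U^-$. If $x_1(r)\le x\le1$, then $U^-(r,x)=-\Phi(r,0)=U(r,x_1(r))$, and \eqref{p} gives $0\le U-U^-\le\omega(r)$. It follows that, for $x\le1$,
\begin{equation}\label{axis}
U(0,x)=U^-(0,x),\qquad0\le U(r,x)-U(0,x)\le r+\omega(r).
\end{equation}
In particular, $U(0,x)=-\Phi(0,0)$ on $[x_0,1]$. As $p\uparrow0$,
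\[
\Phi_p(0,p)=p+\int\log\frac1{2(s-p)}\,d\mu(s)\to x_0 .
\]
Hence $U^-(0,x)>-\Phi(0,0)$ for $x<x_0$. This proves the first assertion.

Being continuous and convex in $x$, the function $U$ is Lipschitz in $x$, uniformly on bounded sets. It is smooth for $r>0$. So it remains to bound $U(r+b,x)-U(r,x)$ for small $r\ge0$ and $b>0$. If $b\ge r$, then \eqref{axis} bounds it by $2b+\omega(2b)$. If $b<r$, then \eqref{Ur} and \eqref{p} bound it by $b+\omega(b)$, because $\omega(r)/r$ is nonincreasing. By concavity, both bounds are at most $C\omega(b)$.
\end{proof}

Let $D=\{z_2\in\C:|z_2-x_0|<1/2\}$ and $g(z_2)=4U(0,\re z_2)$. By Lem.~\ref{spine}, the mean of $g$ over $\partial D$ exceeds $g(x_0)$. So there is a harmonic polynomial $h(z_2)$ with $h<g$ on $\partial D$ and $h(x_0)>g(x_0)$. Let $\Omega$ be the component of $\{z:z_2\in D,\ v(z)<h(z_2)\}$ that contains $(0,x_0,0,\dots,0)$. By \eqref{Ur},
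\[
v(z)\ge g(z_2)+|z_1|^2+|z_3|^2+\dots+|z_n|^2 .
\]
Hence $\Omega$ is bounded, and $\ol\Omega$ does not meet $\{z_2\in\partial D\}$. Thus $u=v-h$ is a solution with $f=1$ that vanishes on $\partial\Omega$ and has modulus $C\omega$.

Finally, $\Omega$ contains points $(0,z_2,0,\dots,0)$ with $\re z_2>x_0$. Near such a point, the restriction of $u$ to the $z_2$-axis is harmonic. If $u$ were $C^2$ there, we would have $u_{\bar22}=0$, which is incompatible with $\ddb u\ge0$ and $\det\ddb u=1$. Thm.~\ref{sharp} is proved. \qed

\section{The Proof of Cor.~\ref{cor}}

i) Since $u<0$ in $\Omega$, we can apply Thm.~\ref{main} with $h=0$ once we know that $u$ is H\"older continuous on $\ol\Omega$. Higher regularity then follows from Schauder theory.

Let $d(z)=\dist(z,\partial\Omega)$. By Harrington's theorem \cite{Har}, there are $\beta>0$ and a psh function $\varrho$ in $\Omega$ with $C^{-1}d^\beta\le-\varrho\le Cd^\beta$. Take a ball $B_R\Supset\Omega$ and let $A=\sup f^{1/n}$. For $\eps>0$ and a large $C'$ independent of $\eps$, the psh function
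\[
\psi_1=\max\{A(|z|^2-R^2),\ C'\eps^{-\beta}\varrho\}
\]
equals $A(|z|^2-R^2)$ on $\{d>\eps\}$. Let $\psi_2$ solve $\det\ddb\psi_2=A^n\mathbf 1_{\Omega\cap\{d\le\eps\}}$ in $B_R$, with zero boundary values. The set $\Omega\cap\{d\le\eps\}$ has measure at most $C\eps$. The uniform estimate for $L^2$ densities \cite{Kol} therefore gives $-C\eps^{1/(2n)}\le\psi_2\le0$. By comparison,
\[
0\ge u\ge\psi_1+\psi_2\ge-C(d/\eps)^\beta-C\eps^{1/(2n)} .
\]
Choosing $\eps=\sqrt{d(z)}$ at each point $z$, we get $|u|\le Cd^\gamma$ for some $0<\gamma\le\alpha$. Now apply (F1) to $u$ and $u(\cdot+\xi)$ in $\Omega\cap(\Omega-\xi)$. It gives $|u(z+\xi)-u(z)|\le C|\xi|^\gamma$, as required.

\medskip
ii) Let $\Sigma$ be the set of points near which $u$ is not $C^{2,\alpha}$. The function $U$ is continuous on $\ol B$, satisfies $\det\ddb U=0$, and lies above $u$. By Thm.~\ref{main} with $h=U$, we have $\Sigma\cap B\subset\{u=U\}$. Conversely, near a point $x\in B\setminus\Sigma$ the function $u$ is strictly psh. It remains psh after we add a small bump at $x$, so $U(x)>u(x)$.

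Let $E$ be a compact subset of $B\cap\{u=U\}$. The functions $\max\{u+c,U\}$ coincide with $u+c$ near $E$, and they converge uniformly to $U$ as $c\downarrow0$. Their Monge-Amp\`ere measures converge weakly to zero, so $\int_Ef=0$. Hence $\Sigma$ has measure zero.

\medskip
iii) Fix $B_R(x)\Subset\Omega$. On this ball, the hypothesis gives $0\le u_\eps-u=o(\eps^{2-2/n})$ and $|D^2u_\eps|=o(\eps^{-2/n})$. By (F2), $\ddb u_\eps\ge\eps^{2-2/n}I$ for small $\eps$. Then
\[
h=u_\eps+\eps^{2-2/n}\big(R^2/2-|z-x|^2\big)
\]
is psh, with $h\le u$ on $\partial B_R(x)$ and $h(x)>u(x)$. By Thm.~\ref{main}, $u$ is $C^{2,\alpha}$ near $x$. \qed

\end{document}
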